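\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\alph*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Mtheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\bE}{\mathbf E}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\rH}{\mathrm H}
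\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\V}{\mathsf V}

\begin{document}
\title[Rationality of complete intersections]{On the rationality problem for smooth complete intersections in flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each prime $p$ we construct a birational invariant from genus-zero Gromov--Witten theory with coefficients in Morava $K$-theory. We give a numerical criterion under which it obstructs the rationality of every smooth member of a family of complete intersections in a flag variety.

In even dimension $n\ge4$ this determines the multidegrees of smooth rational complete intersections in projective space: they are the cubic hypersurfaces and the intersections of at most $n/2+1$ quadrics. In each odd dimension two multidegrees are left undecided. Using odd primes, we show that no smooth hypersurface of degree at least five is birational to a conic bundle. We also show that the fibers of any uniruled fibration on a smooth hypersurface have dimension tending to infinity with the degree, uniformly in the dimension of the hypersurface.
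\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Prelude}

We work over $\C$. There are two classical constructions of smooth rational complete intersections. A cubic of dimension $2m$ containing two disjoint $m$-planes is rational, and so is a general intersection of $c$ quadrics containing a $\PP^{c-1}$. The purpose of this paper is to decide whether a smooth rational complete intersection can have any other multidegree.

For a \emph{very general} member of a family, much is known. Koll\'ar \cite{Kol} proved that very general hypersurfaces of dimension $n$ are not ruled in degree above roughly $2n/3$, and not birational to conic bundles in degree above roughly $3n/4$. Fiammengo \cite{Fia} improved both bounds. After the work of Schreieder \cite{Sch}, Hotchkiss \cite{Hot} and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} showed that very general hypersurfaces of degree at least four are stably irrational. These arguments use degeneration and do not reach an arbitrary smooth member.

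For \emph{every} smooth member, the classical tools are the intermediate Jacobian in dimension three \cite{CG,Bea} and birational rigidity in small Fano index \cite{IM,dF}. The Theory of Hodge Atoms \cite{KKPY} brought Gromov--Witten theory into the subject. It has been applied to fourfolds in flag varieties by Alexeev--Cavenaghi--Galindo--Georgiev--Katzarkov--Martins \cite{ACG}, and developed through the quantum connection in \cite{CCK,CHL}. The question of when irrationality holds for all smooth members of a given multidegree is raised in \cite{CCK}.

Atoms obstruct rationality by comparison with all varieties of dimension $n-2$, which becomes difficult as $n$ grows. We use a different feature of Gromov--Witten theory: the divisibility of the number of rational curves through a point. It requires no knowledge of the centers of a weak factorization.

\subsection*{A birational invariant at each prime}

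Roughly speaking, a smooth projective variety has \emph{Property $\V_p$} if every virtual count of rational curves that lead from a given point to somewhere else vanishes modulo $p$. Ordinary Gromov--Witten invariants have denominators, so we count in Morava $K$-theory of large height. The precise formulation is Definition~\ref{def:V}. Recall that a variety is \emph{ruled} if it is birational to $B\times\PP^1$ for some $B$.

\begin{Mtheorem}[=Theorem~\ref{thm:inv} and Proposition~\ref{prop:fib}]
Property $\V_p$ is a birational invariant of smooth projective varieties. A variety that has it is not ruled. If $p$ is odd, it is not birational to a conic bundle.
\end{Mtheorem}

\subsection*{Obstructions to rationality}

Let $F=G/P$ be a flag variety, $\cE$ a globally generated vector bundle on $F$, possibly zero, and $\cL$ a line bundle. Let
\[
X=\mathscr Z(F,\cE\oplus\cL)
\]
be the zero locus of a regular section, smooth and connected of dimension $n\ge3$. For each Schubert curve $C_i\subset F$ put
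\[
d_i:=c_1(\cL)\cdot C_i,\qquad r_i:=\big(c_1(TF)-c_1(\cE)-c_1(\cL)\big)\cdot C_i .
\]
We consider the following hypotheses.
\begin{enumerate}
\item[(H0)] The restriction $\Pic(F)\to\Pic(X)$ is surjective.
\item[(H1)] $d_i\ge p$ for every $i$.
\item[(H2)] $2(r_i+p-2)\le(n-2)(d_i-p+1)$ for every $i$.
\end{enumerate}

\begin{Mtheorem}[=Theorem~\ref{thm:van}]
If \textup{(H0)--(H2)} hold, then $X$ has Property $\V_p$.
\end{Mtheorem}

No generality assumption is made on $X$. For $p=2$, hypothesis (H2) reads $2r_i\le(n-2)(d_i-1)$. In projective space and in even dimension, it fails exactly when one of the two classical constructions is available.

\subsection*{New irrationality results in all dimensions}

In the next two statements $X\subset\PP^{n+c}$ is a smooth complete intersection of dimension $n\ge3$, cut out by $c\ge1$ equations of degrees at least two. We write $d$ for the largest degree.

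\begin{Mtheorem}[=Theorem~\ref{thm:class}]
If $X$ is ruled, then it is a cubic hypersurface or an intersection of $c\le(n+3)/2$ quadrics. For even $n$, a multidegree has a smooth rational member if and only if it is $(3)$, or $(2,\dots,2)$ with $c\le n/2+1$.
\end{Mtheorem}

For instance, every smooth intersection of a quadric and a cubic, or of two cubics, of dimension at least three is irrational. For odd $n$, smooth rational intersections of $c$ quadrics exist when $c\le(n+1)/2$. Our criterion does not decide the two remaining multidegrees: the cubic, and the intersection of $(n+3)/2$ quadrics. We make no claim about stable rationality.

\begin{Mtheorem}[=Theorem~\ref{thm:mfs}]
If $d\ge5$, or if $d=4$ and $c\ge2$, then $X$ is not birational to a conic bundle. For every $m$ there is a number $d(m)$, independent of $n$ and $c$, such that for $d\ge d(m)$ no dominant rational map from $X$ has uniruled general fiber of dimension at most $m$.
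\end{Mtheorem}

In degree at least five this answers the question on conic bundles raised in \cite{Fia}. We also show that every smooth member of the three families of fourfolds proved very generally irrational in \cite{ACG} is non-ruled (Example~\ref{ex:three}).

\subsection*{The method and its sources}

The virtual class of the curves on $X$ through $x$ is the Euler class of the bundle of equations on the curves of $F$ \cite{KKP}. One of these equations is the $p$-th Taylor coefficient, at $x$, of the section of $\cL$. It takes values in the $p$-th power of a line bundle, and this is the source of divisibility. Two difficulties remain. The coefficient degenerates on multiple covers and when the marked point lies on a contracted component. Moreover, once this equation is dropped, the curves leave $X$, and cohomology classes of $X$ no longer make sense on them. Hypothesis (H2) is what allows us to keep the curves in an open set that retracts onto $X$.

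Birational invariance of the vanishing of rational invariants with a point insertion is due to Hu--Li--Ruan \cite{HLR}. We compare a variety with its blowup on a variant of the $\Gm$-variety used by Iritani \cite{Iri}. The use of Morava $K$-theory of large height as a substitute for counts modulo $p$ comes from Abouzaid--McLean--Smith \cite{AMS}, and localization for such invariants is studied by Yan \cite{Yan}. Integer-valued invariants, and their relation with rational connectedness, appear in \cite{BX,BPX}. The perturbation in Section~\ref{sec:pert} imitates the choice of a generic almost complex structure \cite{MS}.

\section{Gromov--Witten invariants in Morava $K$-theory}

\subsection{Integration on orbifolds: what we need}

Fix a prime $p$. Let $K=K(h)$ be Morava $K$-theory of height $h\ge1$. Its coefficients form the graded field $K^*=\mathbb F_p[v^{\pm1}]$, with $|v|=2p^h-2$. It is complex oriented, and the $N$-series of its formal group law is nonzero for every $N\neq0$. All cohomology classes below are $K^*$-linear combinations of classes coming from complex cobordism $MU$. These are central, so the failure of commutativity at $p=2$ plays no role.

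Our Deligne--Mumford stacks are separated quotients of quasi-projective schemes by linearized actions of reductive groups. Their cohomology is that of the Borel construction. The Borel--Moore homology of a closed substack $M$ of a smooth stack $U$ is $K^*(U,U\smallsetminus M)$, up to a shift. We use three facts.

\begin{enumerate}
\item[(K1)] \emph{Finiteness and integration} (\cite{Rav,GS,Che}; see \cite[\S2.1]{AMS}). For a Deligne--Mumford stack $M$, the ring $K^*(M)$ is finite-dimensional over $K^*$, and a class that restricts to zero on points is nilpotent. Complex orbifolds satisfy Poincar\'e duality. Hence for proper $M$ there is a $K^*$-linear degree map on Borel--Moore homology. It is compatible with representable pushforward and with products by projective manifolds, and it is the usual one on schemes.

\item[(K2)] \emph{Virtual classes} \cite{KP}. A quasi-smooth $M$ has a virtual class in algebraic cobordism, hence in Borel--Moore $K$-homology. These classes are compatible with products, \'etale covers and virtual pullbacks. In particular, the zero locus of a section $s$ of a bundle $E$ has class $e(E,s)\cap[M]^{\vir}$, where $e(E,s)$ is the Euler class with support in that locus. We write $\int_M\gamma\in K^*$ for the degree of $\gamma\cap[M]^{\vir}$.

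\item[(K3)] \emph{Localization} (\cite{GP}, \cite[\S6]{KP}). Let $\Gm$ act on a proper quasi-smooth $M$, and let $\gamma$ be an equivariant class. Pass to a finite cover of $\Gm$ that acts trivially on the fixed locus, and write $K^*(B\Gm)=K^*[[\lambda]]$. Then the sum over the fixed components
\[
\sum_{\cF}\int_{\cF}\frac{\gamma}{e(N^{\vir}_{\cF})}\ \in\ K^*((\lambda))
\]
equals the equivariant integral of $\gamma$, and so lies in $K^*[[\lambda]]$.
\end{enumerate}

In (K3) it suffices to invert $\lambda$, because of (K1). Indeed, the quotient by $\Gm$ of the complement of the fixed locus is Deligne--Mumford, so $\lambda$ is nilpotent there. On a fixed component, the Euler class of a bundle with nonzero weights is a nonzero element of $K^*[[\lambda]]$ plus a nilpotent.

\subsection{Property $\V_p$}

Localization produces marked points that are permuted together with the curves attached to them. We build this into the definition.

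Let $T$ be a smooth connected projective variety, $x\in T$ a point, $\beta$ a numerical curve class and $\ell\ge0$. An \emph{auxiliary stack} is a proper quasi-smooth Deligne--Mumford stack $\cS$ with an $\mathfrak S_\ell$-torsor $\widetilde\cS\to\cS$. If $\mathfrak S_\ell$ acts on $Z$, we write $Z_\cS:=[(Z\times\widetilde\cS)/\mathfrak S_\ell]$. Put
\[
M:=\Mbar_{0,2+\ell}(T,\beta)_\cS ,
\]
where $\mathfrak S_\ell$ fixes the marked points $a_1,a_2$ and permutes the others. Let $\pi$ be the universal curve and $f$ the universal map. The evaluation maps and cotangent lines give a morphism $M\to\big((T\times B\Gm)^{2+\ell}\big)_\cS$.

The \emph{tautological ring} $R(M)\subset K^*(M)$ is the $K^*$-algebra generated by the pullbacks of $MU$-classes along this morphism, and by the Chern classes of $R\pi_*f^*N$ for $N\in\Pic(T)$. Let $I(M)\subset R(M)$ be the ideal generated by the pullbacks, along $(\ev_2,\mathrm{pr})\colon M\to T\times\cS$, of the $MU$-classes that vanish on $\{x\}\times\cS$.

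\begin{definition}\label{def:V}
The variety $T$ has \emph{Property $\V_p$} if for every $(\beta,\ell)$ there is an $h_0$ such that
\begin{equation}\label{eq:V}
\int_M\ev_1^*[x]\cdot\gamma=0
\end{equation}
for all $h\ge h_0$, all auxiliary stacks $\cS$ and all $\gamma\in I(M)$.
\end{definition}

The definition does not depend on $x$, since $T$ is connected. For $\beta=0$ the identity \eqref{eq:V} is automatic, since $\ev_1=\ev_2$.

\section{Birational invariance via localization}

\subsection{Blowups}

\begin{theorem}\label{thm:inv}
Property $\V_p$ is a birational invariant of smooth connected projective varieties.
\end{theorem}

\begin{proof}
By weak factorization \cite{AKMW} it suffices to compare $T$ with its blowup $T'$ along a smooth center $Z$. Choose $x\notin Z$ and an ample line bundle $H$ on $T$.

\emph{The $\Gm$-variety.} For $a\in\mathbb Z$, the bundle $\PP(\cO\oplus H^a)\to T$ has disjoint sections $T_0$ and $T_\infty$, with normal bundles $H^a$ and $H^{-a}$. Let $B$ be its blowup along $Z\subset T_0$, with exceptional divisor $E$. The fiberwise $\Gm$-action lifts to $B$. Its fixed locus consists of $T_\infty\cong T$, the strict transform $T'$ of $T_0$, and a copy of $Z$. The normal bundle of $T'$ is $H^a(-E)$. The fiber $\PP^1_x$ joins the copies of $x$ in $T'$ and $T_\infty$, and it is the only one-dimensional orbit closure through either of them.

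Let $\Phi$ be one of $T',T_\infty$, and assume that the other has Property $\V_p$. We prove it for $\Phi$, for all $\ell$, by induction on the pair $(H\cdot\beta,-E\cdot\beta)$. The lexicographic order on these pairs is well founded on effective classes, because $bH-E$ is ample on $\Phi$ for $b\gg0$. It does not depend on $a$. If $H\cdot\beta=0$, then every curve of class $\beta$ through $x$ is constant. So assume $H\cdot\beta>0$, fix $\ell$, and choose $a$ so that the normal bundle $N$ of $\Phi$ satisfies $N\cdot\beta\ge\ell+2$.

Put $M=\Mbar_{0,2+\ell}(\Phi,\beta)_\cS$. Let $M^B$ be the derived substack of $\Mbar_{0,2+\ell}(B,\beta)_\cS$ on which all marked points map to $\Phi$. Every line bundle on $\Phi$ extends to an equivariant line bundle on $B$ with weight zero along $\Phi$. Hence every $\gamma\in I(M)$ extends equivariantly to $M^B$, by the same expression in the generators. We apply (K3) to $\ev_1^*[x]\cdot\gamma$.

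The stack $M$ is open and closed in the fixed locus, with virtual normal bundle
\[
\mathcal N=R\pi_*\big(f^*N(-\textstyle\sum_i a_i)\big),\qquad \operatorname{rk}\mathcal N=N\cdot\beta-\ell-1>0 .
\]

\emph{The other fixed components.} Let $\cF$ be one of them. Every irreducible component of a curve in $\cF$ either maps to $B^{\Gm}$, or covers an orbit closure and has special points only at its two ends. Follow the path from $a_1$ to $a_2$, and cut it at each node whose smoothing parameter has nonzero weight. We get an ordered sequence of pieces, each with an entry point and an exit point. There are two kinds of piece.
\begin{enumerate}
\item A chain of covers of orbit closures.
\item A \emph{vertex} with side trees attached. The vertex is a stable map of some class $\beta'$ to a component of $B^{\Gm}$. It is marked by the entry, the exit, and $\ell'$ further special points.
\end{enumerate}
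As usual \cite{GP}, $\cF$ with its fixed obstruction theory is the derived fiber product of the moduli of the pieces over the diagonals of the fixed components. Its virtual normal bundle is a sum of terms from the pieces and from the nodes.

A vertex in $\Phi$ has a class $\beta'$ preceding $\beta$. This is clear if $H\cdot\beta'<H\cdot\beta$. Otherwise the rest of the curve has degree zero against $H$. It also has degree zero against the pullback of whichever of $T_0,T_\infty$ is disjoint from $\Phi$. It is therefore contracted by $B\to\PP(\cO\oplus H^a)$. Since it is nonconstant, $-E\cdot\beta'<-E\cdot\beta$. Only finitely many pairs $(\beta',\ell')$ occur, independently of $\cS$. We may thus assume that \eqref{eq:V} holds for every vertex in $T'$ or $T_\infty$.

Let $\cF^\sharp$ be the stack obtained by dropping the gluing conditions at the cut nodes. The integrand extends to $\cF^\sharp$, since each index complex is a sum of terms from the pieces and the nodes. By (K2), the contribution of $\cF$ is the integral over $\cF^\sharp$ of this integrand times one diagonal class for each cut node. We go through the pieces in order. Suppose that the entry of a piece carries the class $[x]$ of $T'$ or $T_\infty$, as it does for the first piece.

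If the piece is a chain, it lies in $\PP^1_x$, so its exit maps to a copy of $x$. The next diagonal then restricts to the class $[x]$ at the next entry.

If the piece is a vertex, collect all the remaining data into a new auxiliary stack $\cS'$. These data are the other pieces, the side trees, the distribution of the marked points, and the point of $\cS$. The torsor on $\cS'$ is that of the orderings of the $\ell'$ special points. The gluing conditions for the side trees are tautological classes with respect to $\cS'$. So are the coefficients in $\lambda$ of the integrand, because the normal bundles of $T'$ and $T_\infty$ are line bundles. Now the next diagonal differs from $1\times[x]$ by a class that vanishes when the exit maps to $x$. By \eqref{eq:V} we may replace it by $1\times[x]$. Again the next entry carries $[x]$.

At the last piece the exit is $a_2$, and $\gamma$ is a sum of multiples of classes that vanish when $a_2$ maps to $x$. The same two arguments then give zero. So $\cF$ does not contribute.

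\emph{Conclusion.} By (K3), the Laurent series $\int_M\ev_1^*[x]\cdot\gamma/e(\mathcal N)$ has no pole, for every $\gamma\in I(M)$. The coefficients of $1/e(\mathcal N)$ lie in $R(M)$. Modulo nilpotents, $1/e(\mathcal N)$ is a scalar series with a pole, as $\mathcal N$ has positive rank and a single nonzero weight. Hence the coefficient $b$ of some negative power of $\lambda$ is a unit of $R(M)$. Replacing $\gamma$ by $b^{-1}\gamma$ gives \eqref{eq:V}.
\end{proof}

\subsection{Fibrations}

\begin{proposition}\label{prop:fib}
Let $T$ have Property $\V_p$.
\begin{enumerate}
\item $T$ is not ruled.
\item If $p$ is odd, $T$ is not birational to a conic bundle.
\item For each $m$ there is a number $N(m)$, depending only on $m$, with the following property. If a dominant rational map from $T$ has uniruled general fiber of dimension at most $m$, then $p\le N(m)$.
\end{enumerate}
\end{proposition}

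\begin{proof}
By Theorem~\ref{thm:inv} we may change the birational model. We take $\cS$ to be a point.

Suppose that $T\to B$ is a morphism with general fiber $\PP^1$ of class $\beta$. For general $x$, the stack $\ev_1^{-1}(x)\subset\Mbar_{0,2}(T,\beta)$ is the fiber through $x$, and it is unobstructed. Taking $\gamma=\ev_2^*c_1(A)$ shows that $p$ divides $A\cdot\beta$ for every line bundle $A$. This fails on $B\times\PP^1$, and it fails for $A=K_T^{-1}$ when $p$ is odd. This proves (a) and (b).

For (c), run a relative minimal model program \cite{BCHM}. It makes $T$ birational to a Mori fiber space whose general fiber is a terminal Fano variety of dimension between $1$ and $m$. Such varieties form a bounded family \cite{Bir}. Embed them by a fixed multiple of the anticanonical class, stratify the Hilbert scheme, and resolve the universal family over each stratum. We obtain finitely many smooth projective families with uniruled fibers over connected bases, each with a relatively ample line bundle $A$. They depend only on $m$, and $T$ is birational to a pullback of one of them. So we may assume that $T\to B$ is a morphism that agrees with this pullback over a dense open subset of $B$, and that $A$ extends to $T$.

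Let $x$ be a general point of a fiber, and let $k$ be the least $A$-degree of a rational curve through $x$ in that fiber. Every genus-zero stable map of degree $k$ to the fiber through $x$ has a single nonconstant component, which is free and birational onto its image. These maps therefore form smooth projective schemes of the expected dimension. Choose $e\ge0$ such that some of them have anticanonical degree $e+2$. Summing over the classes with these two degrees, the number
\[
N=\sum_\beta\big\langle[x],A,\underbrace{A^2,\dots,A^2}_{e}\big\rangle_{0,\beta}
\]
is a positive integer. The integer $k$ is constant in each of our families. So is $N$, with $e$ fixed, by deformation invariance. The same spaces of maps compute the integrals \eqref{eq:V} on $T$, so $p$ divides $N$. Let $N(m)$ be the largest of these finitely many integers.
\end{proof}

\section{Complete intersections in flag varieties}

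We keep the notation of the introduction.

\begin{theorem}\label{thm:van}
Let $X=\mathscr Z(F,\cE\oplus\cL)$ be smooth and connected, of the expected dimension $n\ge3$. If \textup{(H0)--(H2)} hold, then $X$ has Property $\V_p$.
\end{theorem}

\subsection{Reduction to an Euler class}

By (H0), a numerical curve class on $X$ is determined by its image in $F$. Fix a nonzero effective class $\beta$. Effective classes on $F$ are sums of Schubert curves. Thus (H1) and (H2) give, for every nonzero effective $\bar\beta$,
\begin{equation}\label{eq:num}
\cL\cdot\bar\beta\ge p,\qquad 2\big(c_1(TX)\cdot\bar\beta+p-2\big)\le(n-2)\big(\cL\cdot\bar\beta-p+1\big),
\end{equation}
where $c_1(TX)$ stands for $c_1(TF)-c_1(\cE)-c_1(\cL)$.

Let $s=(s_\cE,s_\cL)$ define $X$. The stack of stable maps to $X$ is the derived zero locus of the induced section of $\pi_*f^*(\cE\oplus\cL)$ on the smooth stack of stable maps to $F$ \cite{KKP}. Tautological classes extend to the maps with image in a tubular neighborhood of $X$, by the retraction onto $X$ and by (H0). Hence the integrals \eqref{eq:V} do not change when $s$ is moved slightly. By Bertini's theorem we may assume that $Y:=\{s_\cE=0\}$ is smooth of dimension $n+1$.

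The divisor $X\subset Y$ is ample. Morse theory on $Y\smallsetminus X$ \cite{Bott} gives a compact set $\Sigma\subset Y\smallsetminus X$ and a retraction
\[
\mathsf r\colon Y\smallsetminus\Sigma\longrightarrow X .
\]
Here $\Sigma$ is the union of the finitely many descending cells. They have real dimension at most $n+1$, hence real codimension at least $n+1$ in $Y$.

Fix $x\in X$, and let
\[
\cM:=\ev_1^{-1}(x)\subset\Mbar_{0,2}(F,\beta).
\]
It is a smooth proper stack with projective coarse space $\cM_c$ \cite{FP}. It carries the vector bundle
\[
\bE=\bE_\cE\oplus\bE_\cL:=\pi_*\big(f^*(\cE\oplus\cL)(-a_1)\big),
\]
with a section that we still call $s$. Let $\cM_{\ell,\cS}$ be the analogous stack with $\ell$ further marked points, twisted by $\cS$. It maps to $\cM$. By (K2), the integral \eqref{eq:V} equals
\begin{equation}\label{eq:euler}
\int_{\cM_{\ell,\cS}}\gamma\cdot e(\bE,s).
\end{equation}
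We will deform $s_\cL$ to a sum $\tau+\sigma$, where $\sigma$ and $\tau$ vanish to different orders on one component of the curve.

For a map $f\colon C\to F$ with $f(a_1)=x$, the \emph{core} is the connected component of $f^{-1}(x)$ containing $a_1$. It is a point or a tree of contracted components. A \emph{root} is a point at which a nonconstant component meets the core.

Let $\cM^+\subset\cM$ be the open substack on which $a_2$ is not in the core. For $f\in\cM^+$, let $C_f$ be the first nonconstant component on the path from $a_1$ to $a_2$, and let $o_f$ be its root. Let $q_f$ be the order of the image of $\Aut(f)$ in $\mathrm{GL}(T_{o_f}C_f)$. The map $f|_{C_f}$ factors through a cover of degree $q_f$, so
\begin{equation}\label{eq:deg}
\cL\cdot C_f\ge p\,q_f .
\end{equation}

\subsection{A section of small order}

Choose a rational section $\theta$ of the cotangent line at $a_1$, nonzero on each component of $\cM$. Let $\cM^*\subset\cM$ be a dense open substack on which the domain is smooth, there are no automorphisms, and $\theta$ is regular and nonzero. Let $Q\to\cM_c$ be a projective resolution that is an isomorphism over $\cM^*$, and such that $\Delta:=Q\smallsetminus\cM^*$ is a simple normal crossing divisor.

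Take the real oriented blowup of $Q$ along the components of $\Delta$. Over each component, identify the normal angles modulo $2\pi/p$. The result is a compact polyhedron $Q'\to Q$ in which $\cM^*$ is dense. If a local meromorphic function $g$ on $Q$ is a unit away from $\Delta$, then it is locally a unit times a monomial. Hence $(g/|g|)^p$ extends continuously to $Q'$. Put
\[
\mathcal Z:=\cM\times_{\cM_c}Q'\subset\cM\times Q',\qquad \mathcal Z^+:=\mathcal Z\cap(\cM^+\times Q').
\]

\begin{lemma}\label{lem:unit}
If $2p^h-2>\dim_\R Q$, there are classes $[Q']\in K_*(Q')$ and $u\in MU^*(\cM\times Q')$ such that $u$ is supported on $\mathcal Z$ and the slant product $u/[Q']$ is a unit of $K^*(\cM)$.
\end{lemma}

\begin{proof}
Each boundary face of the real oriented blowup covers its image in $Q'$ exactly $p$ times, with the same orientation. So the fundamental chain is a cycle modulo $p$ on $Q'$, and it maps to $[Q]$. In degrees below $2p^h-2$, connective Morava $K$-homology is naturally isomorphic to $\mathbb F_p$-homology. This gives $[Q']\in K_*(Q')$ mapping to the fundamental class of $Q$.

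Let $\widetilde\cM$ be a resolution of the closure of $\cM^*$ in $\cM\times Q$. Let $u$ be the pullback to $\cM\times Q'$ of its cobordism class. Then $u/[Q']$ is the pushforward of $1$ along $\widetilde\cM\to\cM$. It equals $1$ on $\cM^*$, so it is a unit by (K1).
\end{proof}

\begin{lemma}\label{lem:sigma}
There is a continuous section $\sigma$ of $\bE_\cL$ on $\cM\times Q'$ such that, for every $(f,y)\in\mathcal Z^+$, the restriction of $\sigma(f,y)$ to $C_f$ vanishes at $o_f$ to order exactly $p\,q_f$.
\end{lemma}

\begin{proof}
Fix a trivialization of $\cL_x$. Let $f\in\cM^+$, put $q=q_f$, and let $[U/\Aut(f)]$ be a small analytic chart at $f$. On the curve over $U$ choose a map $t$ to $\PP^1$, with $t(a_1)=0$ and $t(a_2)=\infty$, which on the central fiber has degree one on $C_f$ and is constant on the other components. For $f'\in U$, let $C'$ be the component on which $t$ has degree one, and let $o'$ be the zero of $t$ on $C'$. The lines $T^*_{o'}C'$ form an equivariant line bundle with frame $dt$. After rescaling $t$, the group $\Aut(f)$ acts on $dt$ by a character of order $q$.

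\emph{Rays.} Over $\cM^*$ we have $o'=a_1$, so $\theta=g\,dt$ with $g$ meromorphic. The function $g^q$ is invariant, and it is a unit over $\cM^*$. Hence $\vartheta:=(g/|g|)^{pq}$ extends continuously to the part of $Q'$ over the chart. For $y$ over $f$, put
\[
R_{f,y}:=\R_{>0}\cdot\vartheta(y)\,dt^{pq}\subset(T^*_{o_f}C_f)^{\otimes pq}.
\]
This ray is the limit of the rays spanned by $\theta^{pq}$, so it does not depend on $t$ or on the chart. In particular, the same formula gives $R_{f',y'}$ whenever $C'=C_{f'}$ and $q_{f'}=q$.

Call a vector of $\bE_\cL$ at $(f,y)$ \emph{nonnegative} if on $C_f$ it vanishes at $o_f$ to order at least $pq_f$, and its coefficient of that order lies in $R_{f,y}\cup\{0\}$. Call it \emph{positive} if moreover this coefficient is nonzero. Both conditions define convex cones.

\emph{Local sections.} By \eqref{eq:deg}, the bundle $f^*\cL\otimes t^*\cO(-pq)$ has nonnegative degree on all components. After shrinking $U$, it has a section $\rho$ with $\rho(a_1)=1$. Consider $\vartheta\,t^{pq}\rho$ at a point $(f',y')$. There are two cases.
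\begin{itemize}
\item If $C'\ne C_{f'}$, then $C_{f'}$ precedes $C'$ on the path, and $t$ vanishes identically on it.
\item If $C'=C_{f'}$, then $q_{f'}$ divides $q$. Also $\rho(o')=1$, because both $f'$ and $t$ contract the path from $a_1$ to $o'$.
\end{itemize}
So the section is nonnegative everywhere, and it is positive when $C'=C_{f'}$ and $q_{f'}=q$. Average it over $\Aut(f)$ and multiply it by a cutoff function.

Let $\kappa(f)$ be the $\cL$-degree of the part of the curve on the $a_1$-side of $o_f$. In the first case above, $\kappa(f')<\kappa(f)$. Thus the section is positive on a neighborhood of $(f,y)$ within the subset of $\mathcal Z^+$ on which $(\kappa,q)$ takes the same value. There are finitely many such subsets, and each is second countable. So we can choose countably many of these sections such that at each point of $\mathcal Z^+$ one of them is positive. Add them with rapidly decreasing positive coefficients, and extend the sum from the closed subspace $\mathcal Z$ to $\cM\times Q'$.
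\end{proof}

\subsection{Sections of large order}

For a genus-zero prestable map $f\colon(C,a_1)\to(F,x)$, let $\cH^0_f$ be the space of sections of $f^*\cL$ that vanish on the core and vanish to order at least $p+1$ at every root. For $f\in\cM$, let $\bar f$ be the induced map on $C/\Aut(f)$. Let $\cH_f\subset(\bE_\cL)_f$ be the pullback of $\cH^0_{\bar f}$. If $f\in\cM^+$, the elements of $\cH_f$ vanish on $C_f$ at $o_f$ to order at least $(p+1)q_f$.

\begin{lemma}\label{lem:select}
Every element of $\cH_f$ extends to a continuous section $\tau$ of $\bE_\cL$ near $f$ with $\tau(f')\in\cH_{f'}$ for all $f'$.
\end{lemma}

\begin{proof}
We first prove the statement for $\cH^0$, in any family of prestable maps. The closures of the connected components of the complement of the core are subtrees, one for each root. By linearity, assume that $\tau_0\in\cH^0_f$ is supported on one of them, $D$, with root $o$ on the component $D_0$.

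Locally on the base, choose a map $t$ from the family to $\PP^1$ with $t(a_1)=0$, which on the central fiber has degree one on $D_0$ and is constant on the other components. By \eqref{eq:num}, the bundle $f^*\cL\otimes t^*\cO(-p-1)$ has degree at least $-1$ on $D_0$. It has nonnegative degree elsewhere. So its $\rH^1$ vanishes, and $\tau_0/t^{p+1}$ extends from $D$ to the central fiber, and then to a section $\rho$ on the family.

The section $t^{p+1}\rho$ extends $\tau_0$. On a nearby curve, let $C'$ be the component on which $t$ has degree one. It is nonconstant. The section vanishes to order at least $p+1$ at the zero $o'$ of $t$ on $C'$, and it vanishes identically on the $a_1$-side of $o'$. The core lies on that side, so the section belongs to $\cH^0$.

Now work in a chart $[U/\Aut(f)]$. Let $\tau_0\in\cH_f$, and let $f_\nu\to f$ be a sequence with constant stabilizer $\Gamma$. Over $U^\Gamma$, the quotient of the universal curve by $\Gamma$ is a family of prestable maps, and $\tau_0$ comes from $\cH^0$ of its central fiber. By the above, $\tau_0$ is a limit of elements of $\cH_{f_\nu}$. Thus $f'\mapsto\cH_{f'}$ is lower semicontinuous. Michael's selection theorem \cite{Mic} gives a continuous selection through $\tau_0$, which we average over $\Aut(f)$.
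\end{proof}

\subsection{A perturbation}\label{sec:pert}

We want the curves of $Y$ to meet $\Sigma$ as a dimension count predicts. We achieve this by a perturbation that is compatible with multiple covers and with restriction to subcurves.

A \emph{tree} is a connected curve made of finitely many copies of $\PP^1$, glued at points without forming loops, together with a base point. Several components may pass through one point. We consider maps $f$ from trees to $F$ that send the base point to $x$, and whose class $\bar\beta$ has $\beta-\bar\beta$ effective. For a stable map the base point is $a_1$.

Let $V:=\rH^0(F,\cE)\oplus\C^{M}$, where the integer $M$ is large in terms of $Y$ and $\beta$. Let $\mathcal K\subset F\times V$ be the kernel of the evaluation map onto $\cE$. Let $\alpha$ be a family of $\mathcal K$-valued $(0,1)$-forms $\alpha(w)$ on $F$, depending on $w\in V$ and zero for $|w|\ge1$. We take $\alpha$ in a small ball of the Banach space of such families of class $C^b$, with $b$ large. A \emph{lift} of $f\colon C\to F$ is a continuous map $w=(w',z)\colon C\to V$ that vanishes at the base point and satisfies
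\begin{equation}\label{eq:lift}
\bar\partial w=f^*\alpha(w)
\end{equation}
on each component.

\begin{lemma}\label{lem:lift}
For small $\alpha$, every $f$ has a unique lift, and $\sup|w|=O(\|\alpha\|)$. Lifts are compatible with holomorphic maps of trees. They define a continuous function on the universal curve over $\cM$.
\end{lemma}

\begin{proof}
Given two points of a component, choose a coordinate in which they are $0$ and $\infty$. The equation $\bar\partial w=\nu$ is solvable on $\PP^1$, and the Cauchy formula gives
\[
w(\infty)-w(0)=\frac1\pi\int_0^{2\pi}d\varphi\int_{\R_{>0}e^{i\varphi}}\nu .
\]
The images of the rays in $F$ are semialgebraic arcs of bounded degree. By Crofton's formula, the part of such an arc inside a ball of radius $\delta$ has length $O(\delta)$, uniformly. In particular the total lengths are bounded. Summing the formula along the path from the base point, we see that \eqref{eq:lift} is the fixed point equation of a contraction for the supremum norm. This gives existence, uniqueness and the bound. Compatibility follows from uniqueness.

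For continuity, it suffices to see that the contraction preserves continuous functions on the universal curve. Consider a convergent sequence of stable maps with one extra marked point. Away from the nodes of the limit, the integrands converge uniformly. A small neighborhood of a node on the path contributes little, by the length estimate. A side tree of the limit affects only a set of angles of small measure.
\end{proof}

Since $\alpha$ takes values in $\mathcal K$, the section $\varepsilon(t):=w'(t)\big(f(t)\big)$ of $f^*\cE$ is holomorphic. It defines a small continuous section $\varepsilon$ of $\bE_\cE$ on $\cM$.

Call a lifted map $(f,w)$ \emph{simple} if $f$ is birational onto its image on each component, and distinct components have distinct images in $F\times V$. By the uniqueness argument above, two solutions of \eqref{eq:lift} on the same component that agree at one point are equal. So a simple map is an injective immersion away from finitely many points.

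Fix a combinatorial type of trees with $j$ distinct marked points, different from the base point but allowed to be gluing points. The maps of class $\bar\beta\ne0$ that are birational on each component, taken up to isomorphism, form a complex manifold $\mathcal T$, because $F$ is homogeneous. Rational curves of class $\beta'$ with a marked point over a given point of $F$ depend on $c_1(TF)\cdot\beta'-2$ parameters. Each attaching point adds at most one parameter. Hence
\begin{equation}\label{eq:dimT}
\dim_\C\mathcal T\le c_1(TF)\cdot\bar\beta-2+j .
\end{equation}

\begin{lemma}\label{lem:trans}
\begin{enumerate}
\item At a simple map with marked points $t_1,\dots,t_j$, the derivative of $\big(\varepsilon,z(t_1),\dots,z(t_j)\big)$ with respect to $\alpha$ is surjective. Here $\varepsilon$ ranges over the sections of $f^*\cE$ that vanish at the base point.
\item For generic $\alpha$, every nonconstant lifted map factors through a simple one, by a surjective map of trees.
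\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose a continuous function $\xi\colon C\to V$, smooth on each component and zero at the base point, that induces the desired variations of $\varepsilon$ and of the $z(t_i)$. Then $\nu:=\bar\partial\xi-f^*(\partial_w\alpha)(\xi)$ takes values in $f^*\mathcal K$. Approximate $\nu$ in $L^3$ by forms supported where $(f,w)$ is an injective immersion. We may take these forms to be pullbacks of variations of $\alpha$. The corresponding variations of $w$ converge uniformly to $\xi$. So the image of the derivative is dense in a finite-dimensional space.

(b) By (a), the equation $z(t_1)=z(t_2)$ at two distinct points, one of which may be the base point, imposes $2M$ real conditions. As $M$ is large, \eqref{eq:dimT} and the Sard--Smale theorem show that for generic $\alpha$ all simple maps are injective.

We now build the simple tree $\bar C$ one component at a time, starting from the base point. Let $D$ be the next component of $C$, attached at a point $e$. If $f$ contracts $D$, so does $w$. Otherwise $f|_D$ factors through the normalization $\bar D$ of its image. Attach $\bar D$ to $\bar C$ by identifying the two images of $e$. Then $w|_D$ is the pullback of the lift on $\bar D$. If $\bar D$ has the same image in $F\times V$ as a component of $\bar C$, identify the two. This respects the attaching point, since $\bar C$ is injective. Otherwise the enlarged tree is simple, hence injective.
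\end{proof}

Let $Y^\epsilon\subset F$ be a thin tubular neighborhood of $Y$. Choose a smooth map
\[
(\varrho,\eta)\colon Y^\epsilon\times\C^M\longrightarrow Y\times\R
\]
that is the tubular projection times $0$ on $Y^\epsilon\times\{0\}$, and is submersive in the $\C^M$-directions there. Such a map is obtained from the flows of vector fields that span $TY$.

For a lifted map with image in $Y^\epsilon$, write $\varrho(t)$ and $\eta(t)$ for the values at $(f(t),z(t))$. Call $t$ a \emph{$\Sigma$-point} if $\varrho(t)\in\Sigma$. For small $\alpha$ we have $|\eta|<\pi/2$, and $s_\cL$ is nonzero at the $\Sigma$-points. Also, all curves in the compact set
\[
\cM':=\{s_\cE+\varepsilon=0\}\subset\cM
\]
lie in $Y^\epsilon$. We say that a section $\tau$ of $f^*\cL$ is \emph{aligned} if
\[
\operatorname{Re}\big(e^{i\eta(t)}\,\tau(t)/s_\cL(t)\big)>0\quad\text{at every $\Sigma$-point } t .
\]
This is a convex condition, and it is open in $(f,\tau)$. The section $s_\cL$ is aligned.

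\subsection{The dimension count}

This is where (H2) is used.

\begin{proposition}\label{prop:tau}
For generic small $\alpha$, there is a continuous section $\tau$ of $\bE_\cL$ on $\cM$ such that $\tau(f)\in\cH_f$ for all $f$, and $\tau(f)$ is aligned for all $f\in\cM'$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:select} and a partition of unity, it suffices to find an aligned element of $\cH_f$ for each $f\in\cM'$. Factor the lifted map through an injective simple tree $\bar C$, as in Lemma~\ref{lem:trans}, and let $\bar x$ be its base point. The lift is $\Aut(f)$-invariant, so $C\to\bar C$ factors through $C/\Aut(f)$. Let $\bar\cH$ be the space of sections of $\cL$ on $\bar C$ that vanish at $\bar x$ to order at least $p+1$ on each component through $\bar x$. It pulls back into $\cH_f$.

Suppose that no element of $\bar\cH$ is aligned. The $\Sigma$-points form a compact set. By the separation theorem and Carath\'eodory's theorem, there are distinct $\Sigma$-points $t_1,\dots,t_j$, with $j\ge1$, such that
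\begin{equation}\label{eq:rel}
\sum_{i=1}^j c_i\,\frac{\tau(t_i)}{s_\cL(t_i)}=0\quad\text{for all }\tau\in\bar\cH,\qquad\text{where } c_i\ne0 \text{ and } \arg c_i=\eta(t_i).
\end{equation}

\emph{Shrinking the tree.} The space $\bar\cH$ is a direct sum over the branches of $\bar C$ at $\bar x$. So we may assume that $\bar x$ lies on a single component. By Serre duality on the components, the relation \eqref{eq:rel} is represented by an $\cL^{-1}$-valued meromorphic form $\omega$. It has a pole of order at most $p+1$ at $\bar x$, and at most simple poles at the $t_i$ and at the gluing points. The sum of its residues over the components through a point other than $\bar x$ is $c_i/s_\cL(t_i)$ at $t_i$, and zero elsewhere.

Consider the union of the components on which $\omega\ne0$. Take a connected component of this union that contains some $t_i$. It must contain $\bar x$. Otherwise the residue theorem for $s_\cL\,\omega$ would show that a nonempty sum of the $c_i$ vanishes, whereas $\operatorname{Re}c_i>0$. Replace $\bar C$ by this subtree and keep the points $t_i$ that lie on it. By the residue theorem, \eqref{eq:rel} still holds.

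Now evaluation at the $t_i$ is injective on $\bar\cH$. Indeed, if $\tau\in\bar\cH$ vanishes at all the $t_i$, then $\tau\omega$ has poles only at the gluing points. They are simple, with residues adding to zero at each point. On a tree this forces $\tau\omega=0$, so $\tau=0$. Let $\bar\beta$ be the class of $\bar C$. Then $R:=\dim\bar\cH=\cL\cdot\bar\beta-p$. Since \eqref{eq:rel} is a nontrivial relation,
\begin{equation}\label{eq:j}
j\ge R+1=\cL\cdot\bar\beta-p+1 .
\end{equation}

\emph{Counting parameters.} Consider the open subset of $\mathcal T$ on which $s_\cL(t_i)\neq0$ for all $i$ and evaluation is injective. Over it, the relations $(c_i)\in(\C^*)^j$, up to positive scalars, form a manifold of relative real dimension $2(j-R)-1$. Our configuration satisfies three further conditions:
\begin{itemize}
\item $s_\cE+\varepsilon=0$ on $\bar C$, which is $2c_1(\cE)\cdot\bar\beta$ real equations;
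\item each $\varrho(t_i)$ lies in a cell of $\Sigma$, which has total codimension at least $j(n+1)$;
\item $\eta(t_i)=\arg c_i$ for each $i$, which is $j$ real equations.
\end{itemize}
By Lemma~\ref{lem:trans}(a), the choice of $(\varrho,\eta)$ and the Sard--Smale theorem, these conditions are transverse on the simple maps for generic $\alpha$. This holds simultaneously for the countably many combinatorial types. By \eqref{eq:dimT}, the solutions form a manifold of real dimension at most
\begin{multline*}
2\big(c_1(TF)\cdot\bar\beta-2+j\big)+2(j-R)-1-2c_1(\cE)\cdot\bar\beta-j(n+2)\\
=2\big(c_1(TX)\cdot\bar\beta+p-2\big)-1-j(n-2).
\end{multline*}
By \eqref{eq:j} and \eqref{eq:num} this number is negative, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:van}}

Take $h$ as in Lemma~\ref{lem:unit}. This bound does not depend on $\ell$ or $\cS$. Let $\gamma$ be a class in the ideal of Definition~\ref{def:V}. We show that the integrand of \eqref{eq:euler} is zero.

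Let $\mathcal U\subset\cM$ be the open set of curves in $Y^\epsilon$ that have no $\Sigma$-point. Over $\mathcal U$, each marked point $a_i$ gives a continuous map $\mathsf r(\varrho(a_i))$ to $X$. Using these as evaluation maps, we extend $\gamma$ to a class $\widetilde\gamma$ on the preimage of $\mathcal U$ in $\cM_{\ell,\cS}$. Near the curves of $X$, and for small $\alpha$, these maps are close to the original ones, hence homotopic to them. So the integrand is the class
\[
\zeta:=\widetilde\gamma\cdot e(\bE,s)\in K^*(\cM_{\ell,\cS}),
\]
which is extended by zero using the compact support of the Euler class.

If $a_2$ lies in the core, then $(f,w)(a_2)=(x,0)$, and so $\mathsf r(\varrho(a_2))=x$. A class on $X\times\cS$ that vanishes on $\{x\}\times\cS$ is supported outside a neighborhood of it. Hence $\widetilde\gamma$ is supported on a relatively closed subset lying over $\cM^+$.

Take $\sigma$ and $\tau$ from Lemma~\ref{lem:sigma} and Proposition~\ref{prop:tau}. By compactness, $\tau+\delta\sigma$ is aligned on $\cM'\times Q'$ for some $\delta>0$. On $\cM\times Q'$ consider the two linear homotopies
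\[
(s_\cE,s_\cL)\ \rightsquigarrow\ (s_\cE+\varepsilon,\,s_\cL)\ \rightsquigarrow\ \widetilde s:=(s_\cE+\varepsilon,\ \tau+\delta\sigma).
\]
All their zeros lie over $\mathcal U$. For the first, this is because $\varepsilon$ is small. For the second, a zero lies over $\cM'$, where every section of the homotopy is aligned. An aligned section cannot be zero on a curve that has a $\Sigma$-point. Therefore
\[
\zeta\times1=\widetilde\gamma\cdot e(\bE,\widetilde s)\quad\text{in }K^*(\cM_{\ell,\cS}\times Q').
\]

The section $\widetilde s$ has no zero on $\mathcal Z^+$. Indeed, at $o_f$ the section $\sigma$ has order exactly $pq_f$ on $C_f$, while $\tau$ has larger order. So the supports of $\widetilde\gamma$, of $e(\bE,\widetilde s)$ and of the class $u$ of Lemma~\ref{lem:unit} have empty intersection. Hence $(\zeta\times1)\cdot u=0$. Taking the slant product with $[Q']$ gives $\zeta\cdot(u/[Q'])=0$. The second factor is a unit, so $\zeta=0$. \qed

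\section{Examples}

\subsection{Complete intersections in projective space}

Let $X\subset\PP^{n+c}$ be a smooth complete intersection of dimension $n\ge3$ and degrees $2\le e_1\le\dots\le e_c=d$. Take $\cL=\cO(d)$ and $\cE=\bigoplus_{i<c}\cO(e_i)$. Hypothesis (H0) holds by the Lefschetz theorem, and
\[
r=n+1-\sum_i(e_i-1).
\]

\begin{theorem}\label{thm:class}
If $X$ is ruled, then it is a cubic hypersurface or an intersection of $c\le(n+3)/2$ quadrics. For even $n$, a multidegree has a smooth rational member if and only if it is $(3)$, or $(2,\dots,2)$ with $c\le n/2+1$.
\end{theorem}

\begin{proof}
Take $p=2$. If $d\ge3$ and $X$ is not a cubic hypersurface, then $r\le n-2$, so $2r\le(n-2)(d-1)$. If $d=2$, then $r=n+1-c$, and $2r\le n-2$ exactly when $2c\ge n+4$. In both cases $X$ is not ruled, by Theorem~\ref{thm:van} and Proposition~\ref{prop:fib}(a).

The converse is classical. A Fermat cubic of even dimension $n$ contains two disjoint linear spaces of dimension $n/2$. Taking the third point on the lines that meet both makes it birational to $\PP^{n/2}\times\PP^{n/2}$.

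Now take $c$ general quadrics containing a fixed $\Lambda=\PP^{c-1}$. Their intersection is smooth away from $\Lambda$, by Bertini's theorem. Along $\Lambda$, their differentials form a general $c\times(n+1)$ matrix of linear forms. It drops rank in codimension $n+2-c$, which exceeds $c-1$ when $c\le n/2+1$. So the intersection is smooth. A general $\PP^c\supset\Lambda$ meets each quadric in $\Lambda$ and one further hyperplane, and these $c$ hyperplanes meet in one point. Hence projection from $\Lambda$ is birational onto $\PP^n$.
\end{proof}

\begin{theorem}\label{thm:mfs}
\begin{enumerate}
\item If $d\ge5$, or if $d=4$ and $c\ge2$, then $X$ is not birational to a conic bundle.
\item For every $m$ there is a number $d(m)$, independent of $n$ and $c$, such that for $d\ge d(m)$ no dominant rational map from $X$ has uniruled general fiber of dimension at most $m$.
\end{enumerate}
\end{theorem}

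\begin{proof}
We have $r\le n+2-d$, and $r\le n+1-d$ if $c\ge2$. Suppose that $p\le d-2$, or that $p=d-1$ and $c\ge2$. Then $r+p-2\le n-2$ and $d-p+1\ge2$. So (H1) and (H2) hold, and $X$ has Property $\V_p$. For (a), take $p=3$ and apply Proposition~\ref{prop:fib}(b). For (b), choose a prime $p>N(m)$, put $d(m)=p+2$, and apply Proposition~\ref{prop:fib}(c).
\end{proof}

In dimensions one and two, smooth hypersurfaces of degree at least five are not uniruled, so (a) holds for them too. The number $d(m)$ must grow with $m$. A hypersurface of degree $d$ and large dimension contains a $\PP^{d-2}$. Projection from it is a fibration in Fano hypersurfaces of dimension $d-2$.

\subsection{Quadric sections in other flag varieties}

When $\Pic(F)\cong\mathbb Z$ and $\cL=\cO(2)$, hypothesis (H2) for $p=2$ says that the index of $X$ is at most $n/2-1$. In the next two examples (H0) follows from the Lefschetz theorem.

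\begin{example}[Three families of fourfolds]\label{ex:three}
The very general members of the following families are shown to be irrational in \cite{ACG}.
\[
\begin{array}{c|c|c|c}
F&\dim F&\text{index of }F&\cE\\ \hline
\operatorname{LG}(3,6)&6&4&\cO(1)\\
G_2/P_2&5&3&0\\
\operatorname{OGr}^+(5,10)&10&8&\cO(1)^{\oplus5}
\end{array}
\]
In each case $n=4$ and $r=1$, so (H2) holds with equality. Hence no smooth member of these families is ruled.
\end{example}

\begin{example}[Grassmannians]
A quadric section of $\operatorname{Gr}(k,N)$ has $n=k(N-k)-1$ and $r=N-2$. Hypothesis (H2) becomes $k(N-k)\ge2N-1$. So no smooth quadric section of $\operatorname{Gr}(k,N)$ is ruled when $3\le k\le N-3$ and $N\ge8$.
\end{example}

\begin{example}[The boundary of the criterion]
Cubic fourfolds have $(r,d)=(3,3)$. Ordinary Gushel--Mukai fourfolds and intersections of three quadrics in $\PP^7$ have $(r,d)=(2,2)$. In all three families the index exceeds by one the largest value allowed by (H2) for $p=2$, and all three contain smooth rational members.
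\end{example}

\begin{thebibliography}{AKMW}

\bibitem[ACG+]{ACG} B.~Alexeev, L.~F.~Cavenaghi, G.~Galindo, B.~Georgiev, L.~Katzarkov, P.~A.~M.~Martins, \emph{On the atomic decomposition of complete intersection in flag varieties}, arXiv:2609.21914.

\bibitem[AKMW]{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki, J.~W\l odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002).

\bibitem[AMS]{AMS} M.~Abouzaid, M.~McLean, I.~Smith, \emph{Gromov--Witten invariants in complex and Morava-local $K$-theories}, arXiv:2307.01883.

\bibitem[BBPZ]{BBPZ} C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka, Z.~Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Bea]{Bea} A.~Beauville, \emph{Vari\'et\'es de Prym et jacobiennes interm\'ediaires}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).

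\bibitem[Bir]{Bir} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[Bot]{Bott} R.~Bott, \emph{On a theorem of Lefschetz}, Michigan Math. J. 6 (1959).

\bibitem[BPX]{BPX} S.~Bai, D.~Pomerleano, G.~Xu, \emph{Cohomological splitting over rationally connected bases}, preprint (2024).

\bibitem[BX]{BX} S.~Bai, G.~Xu, \emph{An integral Euler cycle in normally complex orbifolds and $\mathbb Z$-valued Gromov--Witten type invariants}, preprint (2022).

\bibitem[CCK+]{CCK} L.~Carazolli, L.~F.~Cavenaghi, L.~Katzarkov, M.~Kontsevich, P.~A.~M.~Martins, \emph{A quantum connection approach to rationality}, arXiv:2610.06669.

\bibitem[CG]{CG} C.~H.~Clemens, P.~Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972).

\bibitem[Che]{Che} M.~C.~Cheng, \emph{Poincar\'e duality in Morava $K$-theory for classifying spaces of orbifolds}, arXiv:1305.2731.

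\bibitem[CHL]{CHL} J.~Cai, A.~Harder, S.~Lee, \emph{Irrational families of Fano weighted complete intersection fourfolds}, arXiv:2610.18489.

\bibitem[dF]{dF} T.~de Fernex, \emph{Birationally rigid hypersurfaces}, Invent. Math. 192 (2013); erratum, 203 (2016).

\bibitem[Fia]{Fia} E.~Fiammengo, \emph{Hypersurfaces that are far from ruled}, arXiv:2611.22972.

\bibitem[FP]{FP} W.~Fulton, R.~Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem[GP]{GP} T.~Graber, R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem[GS]{GS} J.~P.~C.~Greenlees, H.~Sadofsky, \emph{The Tate spectrum of $v_n$-periodic complex oriented theories}, Math. Z. 222 (1996).

\bibitem[HLR]{HLR} J.~Hu, T.-J.~Li, Y.~Ruan, \emph{Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008).

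\bibitem[Hot]{Hot} J.~Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[IM]{IM} V.~A.~Iskovskikh, Yu.~I.~Manin, \emph{Three-dimensional quartics and counterexamples to the L\"uroth problem}, Mat. Sb. 86 (1971).

\bibitem[Iri]{Iri} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem[KKP]{KKP} B.~Kim, A.~Kresch, T.~Pantev, \emph{Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra 179 (2003).

\bibitem[KKPY]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. 8 (1995).

\bibitem[KP]{KP} Y.-H.~Kiem, H.~Park, \emph{Virtual intersection theories}, arXiv:1908.03340.

\bibitem[Mic]{Mic} E.~Michael, \emph{Continuous selections.~I}, Ann. of Math. 63 (1956).

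\bibitem[MS]{MS} D.~McDuff, D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[Rav]{Rav} D.~Ravenel, \emph{Morava $K$-theories and finite groups}, Contemp. Math. 12 (1982).

\bibitem[Sch]{Sch} S.~Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. 32 (2019).

\bibitem[Yan]{Yan} G.~Yan, \emph{Equivariant localization for $K(n)$-local Gromov--Witten invariants with applications to Gopakumar--Vafa invariants}, arXiv:2611.30975.

\end{thebibliography}
\end{document}
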